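\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\DeclareMathOperator*{\elsup}{ess\,lim\,sup}
\DeclareMathOperator*{\elinf}{ess\,lim\,inf}
\newtheorem{thm}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title{Bounded minimizers of regular convex integrals\\ need not be continuous}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an even, real analytic and uniformly convex integrand $F$, whose Hessian has polynomial growth, such that $\int F(\nabla u)$ has a bounded scalar minimizer which is discontinuous in the interior of the domain. The discontinuity survives perturbations of $F$ and of the boundary values, as well as the addition of an $L^2$ fidelity term with a smooth datum. The example lives in high dimension and is assembled from anisotropic total variations.
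\end{abstract}

\section{Introduction}

This paper concerns the interior continuity of scalar minimizers of
\begin{equation}\label{energy}
\int_\Omega F(\nabla u)+\beta\,\frac{(u-g)^2}{2},
\end{equation}
where $\Omega\subset\R^n$, $F:\R^n\to\R$ is convex and $g$ is bounded. Two cases are of interest:
\begin{enumerate}
\item $\beta=0$, where $u$ is determined by its boundary values. This is the setting of Hilbert's nineteenth problem.
\item $\beta>0$, which for $F(\xi)=|\xi|$ is the denoising model of Rudin, Osher and Fatemi \cite{ROF}.
\end{enumerate}

Continuity theorems for \eqref{energy} are of two kinds. The global ones go back to Miranda \cite{Mir} and rest on comparing $u$ with its translates. They require continuous data and a geometric condition on $\Omega$, but very little from $F$ besides convexity: see Clarke \cite{Cla}, Bousquet \cite{Bou} and Mercier \cite[Sections 3 and 5]{Mer}. The local ones use no information at the boundary, and are known for particular classes of integrands. For the total variation, Mercier \cite[Section 6]{Mer} proved in every dimension that $u$ is continuous on any open set where $g$ is continuous; see also \cite{CCN,Por} for H\"older and Lipschitz estimates.

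It is natural to ask whether the local statement, like the global one, follows from convexity and translation invariance. The examples of Giaquinta \cite{Gia} and Marcellini \cite{Mar87,Mar91} show that a minimizer can be unbounded. This cannot happen when the data are bounded, so the question becomes: \emph{if $F$ is smooth and uniformly convex, is every bounded minimizer continuous?} To our knowledge, this was open even for $\beta=0$ and under the usual $(p,q)$-growth condition
\begin{equation}\label{pq}
\jap{\xi}^{p-2}\,I\ls D^2F(\xi)\ls C\jap{\xi}^{q-2}\,I,\qquad \jap\xi:=(1+|\xi|^2)^{1/2}.
\end{equation}

\vspace{0.3cm}
We show that the answer is negative (Theorem \ref{main}). \emph{For every $p\gs2$, $q=200p$ and $n\gs810p$, there is an even real analytic $F$ satisfying \eqref{pq} which has a bounded minimizer that is discontinuous along a segment.} The same holds for all nearby integrands and boundary values, with or without a fidelity term. Moreover, bounded analytic solutions of $\div\nabla F(\nabla u)=0$ have no common interior modulus of continuity.

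The article is organized as follows.
\begin{itemize}
\item Section \ref{sec:tools} recalls the known results and proves two tools. Together they show that it is enough to find an example for a nonsmooth integrand, provided it is uniformly convex and has polynomial growth.
\item Section \ref{sec:block} deals with an anisotropic total variation in $\R^7$. We deform an affine function, keeping the mean curvature of its level-sets bounded, until the flux becomes very large on a small set.
\item Section \ref{sec:main} iterates this deformation. Where the flux is large, the integrand can be given a large corner in one extra variable. This corner acts as a large right-hand side, which allows a larger flux at the next step. Since a total variation only sees level-sets, the whole oscillation of the function can be carried from each step to the next one. In the limit it is concentrated on a line.
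\end{itemize}

\section{Tools and related results}\label{sec:tools}

In this section $\Omega$ is a ball. We call $u\in W^{1,1}(\Omega)$ a \emph{minimizer} of \eqref{energy} if its energy is finite and does not exceed that of $u+w$ for any $w\in W^{1,1}_0(\Omega)$.

\subsection{Miranda's theorem}

We will use the following classical statement.

\begin{thm}\label{miranda}
Let $F$ be real analytic with $D^2F>0$, and let $V\in\mathcal C^2(\overline\Omega)$. Then $\int_\Omega F(\nabla u)$ has a minimizer equal to $V$ on $\partial\Omega$ which is Lipschitz on $\overline\Omega$ and analytic in $\Omega$.
\end{thm}

Indeed, $V$ satisfies the bounded slope condition, so there is a minimizer among Lipschitz functions \cite{Mir}. It solves the Euler--Lagrange equation, hence minimizes in $W^{1,1}$ by convexity. Its analyticity is the solution of Hilbert's problem completed by De Giorgi and Nash; see the survey \cite{Moo19}.

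\subsection{Known results under $(p,q)$-growth}

Let $\beta=0$ and assume \eqref{pq}. Marcellini \cite{Mar91} proved that minimizers are locally Lipschitz when $q/p$ is close to $1$, and Bella and Sch\"affner \cite{BS} reached $q/p<1+2/(n-1)$. Minimizers are locally bounded if $1/p-1/q\ls1/(n-1)$, and this is sharp \cite{HS}.

Bounded minimizers behave better. They are locally Lipschitz in every dimension when $q<p+2$ \cite{BF}. For integrands of splitting or orthotropic type, no relation between $p$ and $q$ is needed at all \cite{BFZ,BB}.

Bounded discontinuous minimizers are known when the integrand also depends on $x$ \cite{ELM,FMM}; their singularities are dictated by the coefficients. For autonomous integrands with degenerate ellipticity, there are minimizers which are not $\mathcal C^1$ \cite{MooDeg} or not Lipschitz \cite{DF}, but these examples are continuous.

\subsection{Calibrations and stability}

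\begin{defi}
Let $F_0$ be convex. A function $V\in W^{1,2}(\Omega)\cap L^\infty(\Omega)$ with $F_0(\nabla V)\in L^1(\Omega)$ is \emph{calibrated for $F_0$} if there is $\Sigma\in L^2(\Omega;\R^n)$ with $\div\Sigma=0$ and $\Sigma\in\partial F_0(\nabla V)$ almost everywhere.
\end{defi}

The next estimate is an application of the truncation method of De Giorgi and Stampacchia.

\begin{prop}\label{stab}
Assume that $F_0-|\cdot|^2$ is convex and nonnegative, and let $V$ be calibrated for $F_0$. Let $F$ be continuous with $|F-F_0|\ls D$, and let $\beta\gs0$. If $u$ minimizes \eqref{energy} and $|u-V|\ls k_0$ on $\partial\Omega$, then
\[
\|u-V\|_{L^\infty(\Omega)}\ls k_0+C(n)\,|\Omega|^{1/n}\big(2D+\beta\|V-g\|_\infty^2\big)^{1/2}.
\]
\end{prop}

\begin{proof}
Set $D'=2D+\beta\|V-g\|_\infty^2$. For $k\gs k_0$, let $w=(u-V-k)^+\in W_0^{1,2}(\Omega)$ and $E_k=\{w>0\}$. On $E_k$ we have $(V+k-g)^2-(u-g)^2\ls\|V-g\|_\infty^2$. Comparing $u$ with $u-w$ therefore gives
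\[
D'|E_k|\gs\int_{E_k}F_0(\nabla u)-F_0(\nabla V)\gs\int_\Omega\Sigma\cdot\nabla w+|\nabla w|^2=\int_\Omega|\nabla w|^2 .
\]
By the Sobolev and H\"older inequalities, $Y(k):=\int_\Omega w\ls K|E_k|^{1+1/n}$ with $K=C(n)\sqrt{D'}$. Since $Y'=-|E_k|$, the function $Y^{1/(n+1)}$ decreases at rate at least $K^{-n/(n+1)}/(n+1)$ as long as it is positive. Hence $Y$ vanishes at $k_0+(n+1)K|\Omega|^{1/n}$. The lower bound is symmetric.
\end{proof}

\subsection{Smoothing the integrand}

\begin{prop}\label{smooth}
Let $b\gs p\gs2$, and let $G:\R^n\to\R$ be convex and even with $0\ls G\ls C\jap\xi^{b+1}$. There is an even real analytic $F$ which satisfies \eqref{pq} with $q=2b+2$ and
\[
|F-G-\jap\cdot^p|\ls1\quad\text{on }\R^n .
\]
\end{prop}

\begin{proof}
By convexity, $|\nabla G|\ls C\jap\xi^b$. Let $\varrho$ be a standard mollifier, let $\omega(\xi)=\eps\jap\xi^{-b}$, and set
\[
G_\eps(\xi)=\int G(\xi+\omega(\xi)h)\varrho(h)\,dh=\int G(\zeta)\,\varrho\Big(\frac{\zeta-\xi}{\omega(\xi)}\Big)\frac{d\zeta}{\omega(\xi)^n}.
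\]
This function is smooth. The oscillation of $G$ on the ball of center $\xi$ and radius $\omega(\xi)$ is at most $C\eps$, and $|\nabla\omega|+|D^2\omega|\ls C\omega$. Thus $|G_\eps-G|\ls C\eps$ and $|D^2G_\eps|\ls C\eps\omega^{-2}\ls C_\eps\jap\xi^{2b}$.

Fix $\xi_0$. By convexity, $G_\eps$ is touched from below at $\xi_0$ by
\[
G_\eps(\xi_0)+\int\nabla G(\xi_0+\omega(\xi_0)h)\cdot\big(\xi-\xi_0+(\omega(\xi)-\omega(\xi_0))h\big)\varrho(h)\,dh .
\]
Hence $D^2G_\eps\gs-C\eps I$. We choose $\eps$ so that $C\eps\ls1/2$, and recall that $D^2\jap\xi^p\gs2\jap\xi^{p-2}I$.

By Whitney's theorem \cite[Lemma 6]{Whi}, a $\mathcal C^2$ function can be approximated by analytic ones uniformly on $\R^n$, together with its first two derivatives. We approximate $G_\eps+\jap\cdot^p$ in this way within $1/2$ and take the even part.
\end{proof}

\section{A deformation with bounded anisotropic curvature}\label{sec:block}

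In this section we work in $\R^7=\R^3\times\R^3\times\R$, with last basis vector $e$. Points are written $y=(y^+,y^-,t)=(y',t)$ and gradients $\xi=(\xi^+,\xi^-,r)=(\xi',r)$. With $d\omega^\pm$ the uniform probability measure on $S^2$, we set, for $0<\delta\ls1/3$,
\[
\Phi(\xi)=\int_{S^2}\int_{S^2}|\omega^+\cdot\xi^++\omega^-\cdot\xi^-+r|\,d\omega^+d\omega^-,\qquad
\varphi_\delta(\xi)=\Phi\big(\xi',\max(-r,r/\delta)\big)+r .
\]
The norm $\Phi$ is even in $r$, hence nondecreasing in $|r|$. So $\varphi_\delta$ is convex and positively one-homogeneous. Moreover $\Phi\gs|r|$, with equality when $|\xi^+|+|\xi^-|\ls|r|$. Introducing the convex cones
\[
\Gamma=\{|\xi'|\ls r/2\}\subset\Gamma_\delta=\{\delta|\xi'|\ls r/2\},
\]
we obtain
\begin{equation}\label{phi}
(1+\tfrac1\delta)\max(r,0)\ls\varphi_\delta(\xi)\ls\tfrac2\delta|\xi|,\qquad
\varphi_\delta=0\text{ on }-\Gamma,\qquad\varphi_\delta=(1+\tfrac1\delta)r\text{ on }\Gamma_\delta .
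\end{equation}
We will often use that $\Gamma$ contains the closed ball of center $e$ and radius $1/3$.

\begin{thm}\label{block}
There are constants $R\gs1$ and $C$ such that, for every small $\delta$, there is a smooth function $(\lambda,y)\mapsto v_\lambda(y)$ on $[0,1]\times\R^7$ with the following properties.
\begin{enumerate}[i)]
\item $v_\lambda(y)=-t$ if $\lambda=0$ or $|y|\gs R$, and $\|v+t\|_{\mathcal C^2([0,1]\times\R^7)}\ls C$.
\item $v_1(y)=\delta^4t$ if $|y|\ls\delta^4$.
\item For every $\lambda$, $\nabla v_\lambda\neq0$ where $y'\ne0$, and the field $z=\nabla\varphi_\delta(\nabla v_\lambda)$ satisfies $|\div z|\ls C$ in the sense of distributions on $\R^7$.
\end{enumerate}
\end{thm}

\begin{rem}
The field $z$ vanishes for $|y|\gs R$, and its divergence (the anisotropic mean curvature of the level-sets) is bounded independently of $\delta$. Yet for $\lambda=1$ it equals $(1+1/\delta)e$ near the origin. The level-sets there look like a cylinder over a cone, resolved by a small neck, as does a rescaled Bombieri--De Giorgi--Giusti graph \cite{BDG}. The idea of pairing the saddle $|y^+|^2-|y^-|^2$ with an integrand that solves the ultrahyperbolic equation in $\R^3\times\R^3$ comes from Mooney \cite{MooSix}.
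\end{rem}

Let $\mathcal T$ be the linear space of matrices $\operatorname{diag}(m_+I_3,m_-I_3,m_0)$ with $m_++m_-+m_0=0$.

\begin{lem}\label{null}
The gradient of $\Phi$ is locally Lipschitz on $\R^7\setminus\{0\}$. If $v$ is smooth on an open set where $\nabla v\neq0$, then almost everywhere on this set,
\[
|\div\nabla\Phi(\nabla v)|\ls C\,\frac{\dist(D^2v,\mathcal T)}{|\nabla v|}.
\]
\end{lem}

\begin{proof}
Define $\Phi_\eps$ by replacing the absolute value with its mollification $f_\eps$ at scale $\eps$. With $\omega=(\omega^+,\omega^-,1)$,
\[
D^2\Phi_\eps(\xi)=\int_{S^2}\int_{S^2}f_\eps''(\omega\cdot\xi)\,\omega\otimes\omega\,d\omega^+d\omega^- .
\]
Each $\omega\otimes\omega$ is orthogonal to $\mathcal T$, hence so is $D^2\Phi_\eps$. The variable $\omega^\pm\cdot\xi^\pm$ is uniformly distributed on $[-|\xi^\pm|,|\xi^\pm|]$ and $\int f_\eps''=2$, so $|D^2\Phi_\eps|\ls C/|\xi'|$. In addition, $D^2\Phi_\eps=0$ if $|\xi^+|+|\xi^-|<|r|-\eps$. Thus $|D^2\Phi_\eps|\ls C/|\xi|$ for $|\xi|\gs C\eps$. We conclude by letting $\eps\to0$ in $\div\nabla\Phi_\eps(\nabla v)=D^2\Phi_\eps(\nabla v):D^2v$.
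\end{proof}

\begin{proof}[Proof of Theorem \ref{block}]
Since $\partial_r\Phi=0$ on $\{r=0\}$, the gradient of $\varphi_\delta$ is also locally Lipschitz away from $0$. Given $v$, let $z=\nabla\varphi_\delta(\nabla v)$ and $\tilde v(y',t)=v(y',t/\delta)$. Two Lipschitz fields have the same divergence almost everywhere on the set where they agree. Therefore, almost everywhere on $\{\nabla v\ne0\}$,
\begin{equation}\label{twocases}
\div z=\begin{cases}\div\nabla\Phi(\nabla v)&\text{where }\partial_tv\ls0,\\ \big(\div\nabla\Phi(\nabla\tilde v)\big)(y',\delta t)&\text{where }\partial_tv\gs0.\end{cases}
\end{equation}
All functions below have $\nabla v\neq0$ off the axis $\{y'=0\}$. As $z$ is bounded and the axis has codimension six, it is enough to bound $\div z$ off the axis. We perform three successive deformations.

\paragraph{Creating a segment of saddle points.}
Let $I_0=\{y'=0,\ |t|\ls1\}$ and $Q(y')=\frac12(|y^+|^2-|y^-|^2)$. Take $a\in\mathcal C^\infty(\R)$ vanishing on $[-1,1]$ and positive elsewhere. Set $h(t)=-\int_0^ta^4$ and
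\[
w=Q(y')+h(t)-\tfrac12h''(t)|y^+|^2-2t|y'|^4 .
\]
Near $[-1,1]$ we have $|h'''|=a^2|12a'^2+4aa''|\ls a^2$. So, on a small open neighborhood $Z_1$ of $I_0$,
\begin{equation}\label{w}
\partial_tw\ls-\tfrac12a^4-|y'|^4,\qquad|\nabla_{y'}w|\gs\tfrac12|y'|,\qquad\dist(D^2w,\mathcal T)\ls C|y'| .
\end{equation}
For the last inequality, compare $D^2w$ with $\operatorname{diag}((1-h'')I_3,-I_3,h'')$.

Let $\chi\in\mathcal C_c^\infty(Z_1)$ equal $1$ on an open neighborhood $Z_2$ of $I_0$. Choose smooth compactly supported functions $\psi(y')$ and $k(t)$ with $0\ls\psi\ls1$ and $k'\ls1$, such that $\psi k=t$ near $I_0$ and $\{\psi k'=1\}$ is a compact subset of $Z_2$. For a small fixed $\mu>0$, the function
\[
w_0=\mu\chi w-t+\psi k
\]
equals $\mu w$ near $I_0$ and $-t$ outside a compact set. It satisfies $\partial_tw_0<0$ outside $I_0$: in $Z_2$ by \eqref{w}, and elsewhere because $\mu$ is small.

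The first deformation is $v=-(1-\lambda)t+\lambda w_0$, for which $\partial_tv\ls0$. Outside a fixed neighborhood of $I_0$, $|\nabla v|$ is bounded below. Inside it, $|\nabla v|\gs\lambda\mu|y'|/2$ and $\dist(D^2v,\mathcal T)\ls C\lambda|y'|$. In both cases Lemma \ref{null} gives $|\div z|\ls C$.

\paragraph{Opening the neck.}
Let $f$ be smooth and nondecreasing, with $f(t)=t$ near $0$ and $f'=0$ for $|t|\gs1/2$. Since $f'\gs0$ has a bounded second derivative, $|f''|^2\ls Cf'$. The second deformation is $v=w_0+\lambda w_1$, where
\[
w_1=\chi\cdot\big(\delta^4f(t)-\tfrac12\delta^2f''(t)|y^+|^2\big).
\]
Let $Z_3\subset Z_2$ be a fixed neighborhood of $I_0$ on which $w_0=\mu w$. Outside $Z_3$ we have $\partial_tv\ls-c<0$ for small $\delta$, and in $Z_3\cap\{|t|\gs1/2\}$ we have $\nabla v=\nabla w_0$. It remains to treat $Z_3\cap\{|t|<1/2\}$, where $|\nabla_{y'}v|\gs\mu|y'|/4$ and
\begin{align*}
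v&=\mu Q+\lambda\delta^4f-\tfrac12\lambda\delta^2f''|y^+|^2-2\mu t|y'|^4,\\
\partial_tv&=\lambda\delta^4f'-\tfrac12\lambda\delta^2f'''|y^+|^2-2\mu|y'|^4 .
\end{align*}
\begin{itemize}
\item If $\partial_tv\ls0$, then $\lambda\delta^4f'\ls C|y'|^2$, so $\lambda\delta^2|f''|\ls C|y'|$. Hence $D^2v=\mu D^2Q+O(|y'|)$, and $D^2Q\in\mathcal T$.
\item If $\partial_tv\gs0$, then $|y'|^4\ls C\delta^4+C\delta^2|y'|^2$, so $|y'|\ls C\delta$. The mixed derivatives $\nabla_{y'}\partial_t\tilde v$ are bounded by $C\delta^{-1}(\delta^2|y'|+|y'|^3)\ls C|y'|$. Hence
\[
D^2\tilde v(y',\delta t)=\operatorname{diag}\big((\mu-\lambda\delta^2f'')I_3,\,-\mu I_3,\,\lambda\delta^2f''\big)+O(|y'|),
\]
and this diagonal matrix belongs to $\mathcal T$.
\end{itemize}
In both cases, \eqref{twocases} and Lemma \ref{null} give $|\div z|\ls C$.

\paragraph{Flattening the center.}
Near the origin, $w_0+w_1=\delta^4t+\mu(Q-2t|y'|^4)$. Let $\hat\chi$ be a product of rescaled cutoffs, equal to $1$ on $\{|y'|\ls\delta^4,|t|\ls\delta\}$ and supported in the set twice as large. Set $w_2=-\mu\hat\chi\cdot(Q-2t|y'|^4)$, which is bounded in $\mathcal C^2$. The third deformation is $v=w_0+w_1+\lambda w_2$. On $\spt\hat\chi$ we have $\nabla_{y'}v=O(\delta^4)$ and $\partial_tv=\delta^4+O(\delta^7)$. So $\nabla v$ stays in the interior of $\Gamma_\delta$, and $z$ does not change.

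Finally we set $v_\lambda=-t+b_0(\lambda)(w_0+t)+b_1(\lambda)w_1+b_2(\lambda)w_2$, where $b_i$ is smooth and increases from $0$ to $1$ on $[i/3,(i+1)/3]$.
\end{proof}

\section{Local discontinuity}\label{sec:main}

We now come to the main result.

\begin{thm}\label{main}
Let $p\gs2$, $q=200p$ and $n\gs810p$. There exist an even real analytic $F:\R^n\to\R$ satisfying \eqref{pq}, a ball $\Omega$ centered at $0$, and $U\in W^{1,p}(\Omega)\cap L^\infty(\Omega)$ with $F(\nabla U)\in L^1(\Omega)$, such that the following holds.
\begin{enumerate}[i)]
\item The minimizer $u$ of $\int_\Omega F(\nabla u)$ with $u=U$ on $\partial\Omega$ is bounded, and at every point $x_0$ of a diameter of $\Omega$,
\[
\elinf_{x\to x_0}u(x)\ls-\tfrac12,\qquad\elsup_{x\to x_0}u(x)\gs\tfrac12 .
\]
\item The same conclusions hold for every minimizer $u$ of $\int_\Omega\tilde F(\nabla u)+\beta(u-g)^2/2$ with $|u-U|\ls1/4$ on $\partial\Omega$, whenever $\tilde F$ is continuous, $|\tilde F-F|\ls1$, $0\ls\beta\ls1$ and $|g|\ls1$.
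\item There is a uniformly bounded sequence of analytic solutions of $\div\nabla F(\nabla u_j)=0$ in $\Omega$ which is not equicontinuous at $0$.
\end{enumerate}
\end{thm}

\begin{rem}
\begin{itemize}
\item Taking $\beta=1$ and $g=0$ in ii), we see that the local continuity theorem of \cite{Mer} fails if the total variation is replaced by a general convex integrand, even an analytic and uniformly convex one.
\item The discontinuity set reaches $\partial\Omega$, where $U$ is discontinuous. So there is no conflict with the global theorems.
\item The constants $200$ and $810$ are not optimized, and we do not know the smallest dimension in which such an example exists. By Morrey's embedding, it is at least $p$.
\end{itemize}
\end{rem}

In view of Section \ref{sec:tools}, we look for a convex $G$ with polynomial growth and a bounded discontinuous $U$ which is calibrated for $G+\jap\cdot^p$. We apply Theorem \ref{block} cyclically in $M$ groups of seven variables. Each step increases the flux, but shrinks only two groups by more than a constant factor. For large $M$ the flux thus grows much faster than the derivatives of $U$, and the term $\jap\cdot^p$ is a harmless perturbation.

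\subsection{The scales}

Let $N=12p$, $M=\lceil114p\rceil$ and $\gamma=104^{1/M}$. Since $(24p+1)\log104\ls114p$, we have $1<\gamma\ls1+1/(2N)$. For $k>-M$ we set
\[
\delta_k=\delta_0^{\gamma^k},\qquad\tau_k=\delta_k^{-1/8},\qquad\rho_k=\delta_k^{1/4},\qquad S_k=\delta_k^{-N},\qquad\kappa_k=\frac{S_k}{1+1/\delta_k}\ls\delta_kS_k .
\]
A constant $\Lambda>1$ depending only on $p$ will be fixed below, and $\delta_0$ is chosen last. The letter $C$ denotes constants independent of $j$ and $\delta_0$. For each fixed $a>0$, we have $C\Lambda^j\delta_{j-M}^a\ls1$ for all $j\gs1$ once $\delta_0$ is small; we use this finitely many times without comment. We record that
\begin{equation}\label{scales}
\tau_{k+M}=\delta_k^{-13},\qquad\rho_{k+M}=\delta_k^{26},\qquad2S_{k}\ls S_{k+1}\ls\delta_{k+1}^{-1/2}S_{k}.
\end{equation}

We work in $\R^d=(\R^7)^M$. For $x\in\R^d$ and $k\in\mathbb Z$, $x_k\in\R^7$ is the group of variables numbered $k$ modulo $M$, so that $x_{k+M}=x_k$. We write $t_k=x_k\cdot e$, and $\nabla_k$ for the gradient in $x_k$. Similarly a gradient $\xi\in\R^d$ has components $\xi_k$, and $r_k=\xi_k\cdot e$.

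Let $J_j=\{j-M+1,\dots,j\}$. For $k\in J_j$ we define $c_{j,k}$ by $c_{0,k}=\delta_k^{-4}$ and, for $j\gs1$,
\[
c_{j,j}=\frac{\delta_j^{-4}+\delta_j^4}{\rho_j},\qquad c_{j,j-1}=\Lambda c_{j-1,j-1}+\delta_j^{-10},\qquad c_{j,k}=\Lambda c_{j-1,k}\quad(k<j-1).
\]
Each index $k$ belongs to at most $M$ of the sets $J_j$, and $10\gamma<11$. Therefore
\begin{equation}\label{c}
\delta_k^{-4}\ls c_{j,k}\ls\delta_k^{-11}.
\end{equation}
Finally we set
\[
B_j=\{x\in\R^d:\ c_{j,k}|x_k|<1\text{ for all }k\in J_j\},\qquad L_j(x)=\sum_{k\in J_j}c_{j,k}t_k .
\]

\subsection{The approximate functions}

We fix the following smooth functions.
\begin{itemize}
\item $\chi:\R^7\to[0,1]$ equals $1$ for $|y|\ls1/4$ and $0$ for $|y|\gs1/2$. We take $\eta\in(0,1)$ with $\eta|\nabla\chi|\ls1/3$.
\item $\Theta:\R\to[-1,1]$ is nondecreasing, with $\Theta(s)=\pm1$ for $\pm s\gs\eta/2$.
\item $\theta:\R\to[-3,3]$ satisfies $0\ls\theta'\ls1$, $\theta(s)=s$ for $|s|\ls2$, and $\theta'(s)=0$ for $|s|\gs3$. We write $\theta_a(s)=a\theta(s/a)$.
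\end{itemize}
We construct smooth functions $U_j$ on $B_0$ such that
\begin{equation}\label{state}
U_j=\sum_{k\in J_j}\tau_kt_k+\Lambda^{-j}L_j+\Theta(L_j)\quad\text{on }B_j .
\end{equation}
For $j=0$ this is the definition of $U_0$.

Let $j\gs1$. We abbreviate $\delta=\delta_j$, $\rho=\rho_j$, $L=L_{j-1}$, $c_k=c_{j-1,k}$ and $c=c_{j-M}$. Let $v$ be given by Theorem \ref{block} for this $\delta$. With $\ell_0=1$ and $\ell_i=4^{-i}\eta/M$ for $1\ls i\ls4$, define
\[
\chi_i(x)=\prod_{k\in J_{j-1}}\chi(c_kx_k/\ell_i),\qquad0\ls i\ls4 .
\]
Then $\chi_i=1$ near $\spt\chi_{i+1}$, and $|L|\ls\eta/8$ on $\spt\chi_1$. By \eqref{scales} and \eqref{c},
\begin{equation}\label{small}
c\rho\ls\delta_{j-M}^{15},\qquad c\ls\delta_{j-M}^2\tau_j,\qquad\tau_j\rho=\delta_{j-M}^{13}.
\end{equation}
In particular the $\chi_i$ do not depend on $x_j$ in the region $|x_j|\ls R\rho$. We set
\begin{multline*}
W=\Lambda L-\Big(\frac1\rho+\Lambda c\Big)\chi_1\,\theta_{2R\rho}(t_j)+\Big[v_{\chi_3(x)}\Big(\frac{x_j}\rho\Big)+\frac{t_j}\rho\Big]\\
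+\chi_4\,\theta\Big(\delta^{-8}v_1\Big(\frac{x_j}{\rho}\Big)+\delta^{-10}t_{j-1}\Big).
\end{multline*}
The second term reverses the slope in $t_j$, the third one inserts the deformation, and the last one steepens the function across the neck. We let $U_j=U_{j-1}$ outside $B_{j-1}$ and, in $B_{j-1}$,
\begin{multline}\label{Uj}
U_j=\sum_{k\in J_{j-1}}\tau_kt_k+(\tau_j-\tau_{j-M})\chi_2\,\theta_{R\rho}(t_j)+\Lambda^{-j}W\\
+\frac{1+\Theta(W)}2\,\Theta(L+\eta\chi_0)+\frac{1-\Theta(W)}2\,\Theta(L-\eta\chi_0).
\end{multline}
Outside $\spt\chi_0$ we have $W=\Lambda L$ and $U_j=U_{j-1}$, so $U_j$ is smooth. On $\spt\chi_1$ the second line of \eqref{Uj} equals $\Theta(W)$.

We require $\Lambda\gs4/\ell_4$, so that $B_j\subset\{\chi_4=1\}\subset B_{j-1}$. On $B_j$ we also have $|x_j|\ls\delta^4\rho$ and $|t_{j-1}|\ls\delta^{10}$. Hence $W=L_j$ there, by Theorem \ref{block} ii), and \eqref{state} follows.

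The flux associated with this step is
\[
z_j(x)=\nabla\varphi_{\delta}\big((\nabla v_{\chi_3(x)})(x_j/\rho)\big)\in\R^7,
\]
which we also view as a vector of $\R^d$ lying in the $j$-th group. It vanishes outside $\spt\chi_3$. When the other groups of variables are frozen, it is a rescaling of the field in Theorem \ref{block} iii) with a constant $\lambda$. Therefore
\begin{equation}\label{z}
|\div z_j|\ls C/\rho_j\ \text{ in }\R^d,\qquad z_j=0\ \text{ outside }B_{j-1},\qquad\kappa_jz_j=S_je\ \text{ on }B_j .
\end{equation}

\begin{lem}\label{grad}
One can choose $\Lambda$, and then $\delta_0$, so that the following holds for all $j\gs1$. On $B_{j-1}$ we have $|U_j|\ls C$ and $|D^2U_j|\ls\delta_j^{-23}$, and $\xi=\nabla U_j$ satisfies
\begin{enumerate}[a)]
\item $|\xi_k|\ls\delta_k^{-12}$ for $k\in J_j$;
\item $\xi_k\in(\tau_k+1)e+\Gamma$ for $j-M<k<j$;
\item $|\xi_j|\ls\delta_j\,r_{j-1}$;
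\item $z_j\in\partial\varphi_{\delta_j}(\xi_j-\tau_je)$ almost everywhere.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{c} and Theorem \ref{block} i), we have $|W|\ls C$, $|\nabla_kW|\ls C\delta_k^{-11}$ for $k\in J_j$, and $|D^2W|\ls C\delta^{-22}$. The bounds on $U_j$ and $D^2U_j$ follow, as does a).

Let $T=(\tau_j-\tau_{j-M})\chi_2\theta_{R\rho}(t_j)$. Differentiating \eqref{Uj} gives, for $k\in J_{j-1}$,
\begin{equation}\label{dU}
\xi_k=\tau_ke+\nabla_kT+m\nabla_kW+m_+\nabla_k(L+\eta\chi_0)+m_-\nabla_k(L-\eta\chi_0),
\end{equation}
where $\Lambda^{-j}\ls m\ls C$, $0\ls m_\pm\ls C$, and $m_\pm=0$ on $\spt\chi_1$. We denote by $\nu\in[0,1]$ the product of $\chi_4$ and of $\theta'$, evaluated as in the last term of $W$.

\paragraph{Proof of b).} Let $j-M<k<j$. Then
\[
\big|\nabla_kW-\Lambda c_ke-1_{\{k=j-1\}}\nu\delta^{-10}e\big|\ls C_1c_k .
\]
The error comes from the derivatives of $\chi_1,\chi_3,\chi_4$. Since $\Lambda c\rho\ls1$, the constant $C_1$ does not depend on $\Lambda$. We fix $\Lambda=\max(3C_1+4,\,4/\ell_4)$.

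By \eqref{small}, $|\nabla_kT|\ls C\tau_j\rho c_k\ls mc_k$. The last two terms of \eqref{dU} belong to $\Gamma$ by the choice of $\eta$. The ball of center $(\Lambda-1)e$ and radius $C_1+1$ is also contained in $\Gamma$. Thus
\begin{equation}\label{cone}
\xi_k\in\big(\tau_k+mc_k+1_{\{k=j-1\}}m\nu\delta^{-10}\big)e+\Gamma .
\end{equation}
As $mc_k\gs\Lambda^{-j}\delta_k^{-4}\gs\delta_k^{-3}$, this proves b).

\paragraph{Proof of c).} In the $j$-th group, with the gradients of $v$ evaluated at $x_j/\rho$,
\begin{equation}\label{dW}
\nabla_jW=\Lambda ce-\Big(\frac1\rho+\Lambda c\Big)\chi_1\theta_{2R\rho}'(t_j)e+\frac1\rho\big(\nabla v_{\chi_3}+e+\nu\delta^{-8}\nabla v_1\big)+O(c).
\end{equation}
The term $O(c)$ collects the derivatives of the cutoffs and vanishes for $|x_j|<R\rho$. Using \eqref{dU} with $k=j-M$ and \eqref{small}, we get $|\xi_j|\ls2\tau_j+Cm(1+\nu\delta^{-8})/\rho$. On the other hand, \eqref{cone} gives both $r_{j-1}\gs\delta^{-2}$ and $r_{j-1}\gs\delta^{-2}m(1+\nu\delta^{-8})$. Hence $|\xi_j|\ls C\delta^{7/4}r_{j-1}\ls\delta r_{j-1}$.

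\paragraph{Proof of d).} Suppose first that $\chi_3(x)>0$ and $|x_j|<R\rho$. Then $\chi_1=\chi_2=1$ near $x$, and $\chi_3=1$ if $\nu\ne0$. So \eqref{dU} and \eqref{dW} reduce to
\[
\xi_j-\tau_je=\frac m\rho(1+\nu\delta^{-8})\nabla v_{\chi_3},
\]
and d) follows from the homogeneity of $\varphi_\delta$.

At all other points, $\nabla v_{\chi_3}=-e$, $\nu\nabla v_1=-\nu e$ and $z_j=0$. By \eqref{phi}, it suffices to show that $\xi_j-\tau_je\in-\Gamma$.
\begin{itemize}
\item If $\chi_2\theta_{R\rho}'(t_j)=0$, then $\xi_j=-ae+O(\tau_{j-M}+c)$ for some $a\gs0$. By \eqref{small}, the error is at most $\tau_j/3$.
\item Otherwise $\chi_1\theta_{2R\rho}'(t_j)=1$ and $m_\pm=0$. Since $\chi_2\theta'_{R\rho}\ls1$ and $\tau_j\rho\ls m$, we find $\xi_j-\tau_je=-ae+\frac m\rho(-e+O(c\rho))$ for some $a\gs0$, and $c\rho$ is small.
\end{itemize}
In both cases $\xi_j-\tau_je\in-\Gamma$.
\end{proof}

\subsection{The integrand}

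We add one variable $s\in\R$, with dual variable $\zeta$. Let
\[
A_j(\xi)=\sum_{0\ls k\ls j}S_k(r_k-\tau_k),
\]
with $A_j=0$ for $j<0$. For $j\gs1$ we define the convex functions
\[
H_j(\xi,\zeta)=A_{j-1}(\xi)+\kappa_j\varphi_{\delta_j}(\xi_j-\tau_je)+S_{j-1}|\zeta|,
\]
and we set
\[
G(\xi,\zeta)=\sup_{j\gs1}\ \max\big(0,\,H_j(\xi,\zeta),\,H_j(-\xi,-\zeta)\big).
\]
This function is convex, even and nonnegative.

\begin{lem}\label{G}
The ratio $G/\jap\cdot^{8N+1}$ is bounded. If $\xi$ satisfies a), b) and c) of Lemma \ref{grad} for some $j\gs1$, then $G(\xi,0)=H_j(\xi,0)$.
\end{lem}

\begin{proof}
We use two consequences of \eqref{phi}. First, $\varphi_{\delta_k}(\xi_k-\tau_ke)=0$ when $|\xi_k|\ls\tau_k/3$. Second, by subadditivity,
\begin{equation}\label{sub}
S_k(r_k-\tau_k)\ls\kappa_k\varphi_{\delta_k}(\xi_k-\tau_ke)\ls\kappa_k\varphi_{\delta_k}(\xi_k)\ls2S_k|\xi_k| .
\end{equation}

Let $X=|(\xi,\zeta)|$, and let $i\gs1$ be the smallest index with $X\ls\tau_{i+1}/3$. For $k\ls i+1$ we have $H_k\ls4S_iX$. For $k\gs i+2$,
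\[
H_k=A_i+\sum_{i<l<k}S_l(r_l-\tau_l)+S_{k-1}|\zeta|\ls A_i\ls2S_iX .
\]
If $i\gs2$, then $S_i=\tau_i^{8N}\ls(3X)^{8N}$. This proves the growth bound.

Now let $\xi$ satisfy a), b) and c). We take $\zeta=0$ and omit it from the notation.

\emph{Old indices.} For $k\ls j-M$, both $|A_k(\pm\xi)|$ and, if $k\gs1$, $H_k(\pm\xi)$ are at most $E:=CS_{j-M}\delta_j^{-12}$. Since $S_{j-M}=\delta_j^{-N/104}$ and $N\gs24$, we have $E\ls C\delta_jS_j\ls S_{j-1}/2$. By b),
\[
H_j(\xi)\gs A_{j-1}(\xi)\gs S_{j-1}-E\gs E>0 .
\]

\emph{Recent indices.} Let $j-M<k<j$ and $k\gs1$. By b) and \eqref{phi}, $H_k(\xi)=A_k(\xi)\ls A_{j-1}(\xi)$. Also $-\xi_k-\tau_ke\in-\Gamma$, so $H_k(-\xi)=A_{k-1}(-\xi)\ls E$.

\emph{The index $j$.} By b), \eqref{sub}, c) and \eqref{scales},
\[
H_j(-\xi)\ls E-S_{j-1}r_{j-1}+2S_j\delta_jr_{j-1}\ls E .
\]

\emph{Later indices.} For $k>j$, a) and \eqref{scales} give $|\xi_k|\ls\tau_k/3$. Hence, using \eqref{sub},
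\[
H_k(\pm\xi)=A_{k-1}(\pm\xi)\ls A_j(\pm\xi)\ls H_j(\pm\xi).
\]
Every term in the definition of $G(\xi,0)$ is therefore at most $H_j(\xi)$.
\end{proof}

\subsection{The calibration}

Since $n\gs810p\gs d+1$, we can write the points of $\R^n$ as $(x,s,s')\in\R^d\times\R\times\R^{n-d-1}$. We regard $U_j$ as independent of $(s,s')$, and $G$ as independent of the variables dual to $s'$. Let
\[
F_0=G+\jap\cdot^p\quad\text{on }\R^n,\qquad\mathcal O=B_0\times(-1,1)\times\R^{n-d-1}.
\]
The sets $B_j$ shrink to $\{0\}$, so the sequence $U_j(x)$ is eventually constant for $x\neq0$. We call $U$ its limit.

\begin{lem}\label{calib}
The functions $U_j$ ($j\gs1$) and $U$ are uniformly bounded. In every ball $\Omega\Subset\mathcal O$, they belong to $W^{1,p}$ and are calibrated for $F_0$.
\end{lem}

\begin{proof}
The uniform bound is contained in Lemma \ref{grad}. On $B_0$, set
\[
\sigma_j=\nabla A_0+\sum_{k=1}^j\kappa_kz_k+p\jap{\nabla U_j}^{p-2}\nabla U_j,\qquad\Sigma_j=(\sigma_j,\,-s\div\sigma_j,\,0).
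\]
The field $\Sigma_j$ is bounded and divergence free in $\mathcal O$. For $j\gs2$ it agrees with $\Sigma_{j-1}$ where $x\notin B_{j-1}$. By induction, it is thus enough to check that $\Sigma_j\in\partial F_0(\nabla U_j)$ for almost every $x\in B_{j-1}$.

There, \eqref{z} shows that
\[
\sigma_j=\nabla A_{j-1}+\kappa_jz_j+p\jap{\nabla U_j}^{p-2}\nabla U_j .
\]
By \eqref{z}, Lemma \ref{grad}, $N=12p$ and \eqref{scales},
\[
|\div\sigma_j|\ls C\frac{\kappa_j}{\rho_j}+C\delta_j^{-12(p-2)-23}\ls C\delta_j^{3/4}S_j\ls S_{j-1}.
\]
Together with Lemma \ref{grad} d), this says that $(\nabla A_{j-1}+\kappa_jz_j,\,-s\div\sigma_j)$ is a subgradient of $H_j$ at $(\nabla U_j,0)$. By Lemma \ref{G}, $H_j$ touches $G$ from below at that point. So this vector is also a subgradient of $G$, and $U_j$ is calibrated.

We now pass to the limit. For $x\in B_{j-1}$ we have $|\Sigma_j|+|\nabla U_j|^p\ls CS_j=C\delta_j^{-12p}$, whereas by \eqref{c},
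\[
|B_{j-1}|\ls C\delta_{j-M}^{28M}=C\delta_j^{28M/104}\ls C\delta_j^{30p}.
\]
Hence $U_j\to U$ in $W^{1,p}(\Omega)$, and $\Sigma_j$ converges in $L^2(\Omega)$ to a divergence free field $\Sigma$. Both sequences are eventually constant at almost every point, so $\Sigma\in\partial F_0(\nabla U)$. Finally, $F_0(\nabla U)\ls F_0(0)+\Sigma\cdot\nabla U$ is integrable.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We first check that $U$ is discontinuous. Consider the nonempty open sets
\[
E_j^\pm=\{x\in B_j:\ \pm c_{j,k}t_k>1/2\text{ for all }k\in J_j\}.
\]
They do not meet the support of the cutoff $\chi_0$ of step $j+1$, so $U=U_j$ on them. Moreover $\Theta(L_j)=\pm1$ on $E_j^\pm$. By \eqref{state} and \eqref{c},
\begin{equation}\label{osc}
\sup_{E_j^\pm}|U\mp1|=\sup_{E_j^\pm}|U_j\mp1|\ls\sum_{k\in J_j}\delta_k^3+M\Lambda^{-j}\longrightarrow0 .
\end{equation}

By Lemma \ref{G}, Proposition \ref{smooth} applies with $b=8N=96p$. It provides an even analytic $F$ with $|F-F_0|\ls1$, which satisfies \eqref{pq} because $2b+2\ls200p$. Note that $F_0-|\cdot|^2$ is convex and nonnegative.

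Let $C_2$ be a bound for $|U|$ and all the $|U_j|$. With $C(n)$ the constant of Proposition \ref{stab}, choose a ball $\Omega\Subset\mathcal O$ centered at $0$ so small that
\[
C(n)|\Omega|^{1/n}\big(4+(C_2+1)^2\big)^{1/2}\ls\tfrac14 .
\]
If $u$ is as in ii), Proposition \ref{stab} with $V=U$, $D=2$ and $k_0=1/4$ gives $|u-U|\ls1/2$ almost everywhere. So $u$ is bounded. By \eqref{osc}, its essential upper limit is at least $1/2$, and its essential lower limit is at most $-1/2$, at every point of $\Omega\cap\{x=0\}$. This set contains a diameter, and ii) is proved.

Since $F$ is uniformly convex and $F(\nabla U)\in L^1(\Omega)$, the minimizer with boundary values $U$ exists and is unique. Thus i) is a particular case of ii).

Finally, let $u_j$ be the analytic minimizer given by Theorem \ref{miranda} for the smooth boundary values $U_j$. Proposition \ref{stab} with $V=U_j$ and $k_0=0$ gives $|u_j-U_j|\ls1/4$. The $u_j$ are therefore uniformly bounded. By \eqref{osc}, for large $j$ the oscillation of $u_j$ on $B_j\times\{0\}$ exceeds $1$, and these sets shrink to the origin. This proves iii). \qed

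\end{document}
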